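\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\def\C{{\mathbf C}}
\def\R{{\mathbf R}}
\def\Z{{\mathbf Z}}
\def\Q{{\mathbf Q}}
\def\A{{\mathbf A}}
\def\OO{{\mathbb O}}
\def\JJ{{\mathbb J}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cF{{\mathcal F}}
\def\cH{{\mathcal H}}
\def\cL{{\mathcal L}}
\def\cQ{{\mathcal Q}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\def\p{{\mathfrak p}}
\def\fo{{\mathfrak o}}

\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

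\begin{document}
\title{Special cycles on Cayley hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a congruence quotient of the Cayley hyperbolic plane, the symmetric space of $F_{4(-20)}$. The closed octonionic lines in $X$ are totally geodesic cycles of the middle dimension. We prove that their classes in $H^8(X)$ are the Fourier coefficients of Hilbert modular forms of weight twelve. This extends the theorems of Hirzebruch--Zagier and Kudla--Millson to the remaining symmetric space of noncompact type and rank one. For compact $X$ we also determine the span of the lines as a Hecke module: it consists of the Cayley class and one exceptional theta lift for each cuspidal representation of $\PGL_2$ of weight twelve. As applications we obtain explicit relations among the lines, and the exact dimension of their span at hyperspecial level.
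\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This paper treats the rank one case that is left open by the work of Kudla and Millson \cite{KM1,KM2,KM90}. Extending a theorem of Hirzebruch and Zagier \cite{HZ}, they attached modular forms to totally geodesic cycles on arithmetic quotients of the symmetric spaces of $\mathrm{O}(p,q)$, $\mathrm{U}(p,q)$ and $\mathrm{Sp}(p,q)$. For $q=1$ these are the real, complex and quaternionic hyperbolic spaces, and the basic cycles are the hyperplanes. The missing space is the Cayley hyperbolic plane $D=F_{4(-20)}/\Spin(9)$, of dimension $16$. Its hyperplanes are the \emph{octonionic lines}, which are copies of real hyperbolic $8$-space. The classical construction starts from a Hermitian vector space and its Weil representation, and neither is available over the octonions. We prove that the lines satisfy a modularity theorem nevertheless, and in the compact case we determine their span.

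We first describe the quotients. Let $k$ be a totally real field with real places $v_1,\dots,v_d$. Let $C$ be the totally definite octonion algebra over $k$, and let $J=H_3(C)$, with trace pairing $(\cdot,\cdot)$. Choose $\epsilon\in k$ negative at $v_1$ and positive at the other real places, and put $E=\diag(1,1,\epsilon)$. Let $G$ be the group of linear automorphisms of $J$ that preserve the determinant and fix $E$. It has type $F_4$; it is $F_{4(-20)}$ at $v_1$ and compact at $v_2,\dots,v_d$. For a compact open subgroup $K\subseteq G(\A_f)$ put
\[\Gamma=G(k)\cap K,\qquad X=X_K=\Gamma\backslash D.\]
The space $X$ is compact exactly when $k\ne\Q$. By arithmeticity \cite{Cor,GS} and the classification of Albert algebras \cite{SV}, every lattice in $F_{4(-20)}$ has a conjugate commensurable with one of these groups $\Gamma$.

The space $D$ is the $G(k_{v_1})$-orbit of the positive definite element $\diag(1,1,-\epsilon)$ of $J\otimes k_{v_1}$. Denote by $J_1^+$ the set of $T\in J$ that have rank one and are totally positive semidefinite. If $T\in J_1^+$ and $(T,E)$ is totally positive, then
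\[L_T=\{x\in D:(T,x)=(T,E)\}\]
is an octonionic line. Its image in $X$ is a cycle $Z(T)$, with Poincar\'e dual $[Z(T)]\in H^8(X,\Q)$. Every line whose image in $X$ has finite volume arises in this way. Let $\kappa\in H^8(X,\R)$ be the \emph{Cayley class}, the class of the invariant form on $D$ that corresponds to a generator of $H^8(\OO\mathbf P^2,\Z)$. Signs are fixed in subsection \ref{subsec:lines}.

The cycles will be weighted by the coefficients of \emph{theta functions}. By these we mean the holomorphic modular forms of weight four that lie in the automorphic minimal representation of the Hermitian group of type $E_7$ attached to $J$. They have Fourier expansions $a(0)+\sum_{T\in J_1^+}a(T)q^T$. For $k=\Q$ the basic example is Kim's form \cite{Kim}
\[F_{Kim}=\frac1{240}+\sum_{T\in J_1^+\cap J_\Z}\sigma_3(c(T))\,q^T.\]
Here $J_\Z$ is the lattice defined by Coxeter's integral octonions, and $c(T)$ is the largest integer dividing $T$ in $J_\Z$.

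\begin{theorem}\label{thm:mod}
Let $a(T)$ be the Fourier coefficients of a theta function fixed by $K$. Then
\[a(0)\,\kappa+\sum_{\substack{T\in\Gamma\backslash J_1^+\\ (T,E)\gg0}}a(T)\,[Z(T)]\,q^{(T,E)}\]
is a holomorphic Hilbert modular form of parallel weight $12$ with values in $H^8(X,\C)$.
\end{theorem}

Our second result says that every cusp form of weight $12$ on $\PGL_2$ is seen by the lines, and identifies its contribution. The group $G(\A_f)$ acts on $\cH=\varinjlim_K H^8(X_K,\C)$. Let $\cS\subseteq\cH$ be the span of the classes $[Z(T)]$ of all levels. For a representation $\pi_v$ of $\PGL_2(k_v)$, write $\Theta(\pi_v)$ for its theta lift to $G(k_v)$ through the minimal representation of $E_7$.

\begin{theorem}\label{thm:span}
Suppose $k\neq\Q$. Then, as a representation of $G(\A_f)$,
\[\cS\simeq\C\kappa\oplus\bigoplus_\pi\Theta(\pi_f),\qquad \Theta(\pi_f)={\bigotimes_{v<\infty}}'\,\Theta(\pi_v).\]
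Here $\pi$ runs over all cuspidal automorphic representations of $\PGL_2(\A)$ of parallel weight $12$. The summands are nonzero, irreducible and pairwise non-isomorphic.
\end{theorem}

To our knowledge, no modularity theorem was known for these cycles. Geometric arguments like those of Millson and Raghunathan \cite{MR} show that particular geodesic cycles are nonzero, but they do not produce relations. Later extensions of Kudla--Millson theory, such as \cite{Gar}, use the Weil representation of a classical group; see \cite{GT} for a recent survey. One can pull back the orthogonal theory along the $26$-dimensional representation of $G$, which has signature $(10,16)$. This gives classes in degrees divisible by $10$ or $16$, and so it misses the lines.

The closest earlier work concerns the compact form of $F_4$ over $\Q$, whose symmetric space is a point. There Elkies and Gross \cite{EG} obtained forms of weight $12$ by restricting $F_{Kim}$, and Shan \cite{Shan} proved the nonvanishing of the global theta lift from $\PGL_2$. The $p$-adic correspondence is due to Savin \cite{Sav} and Karasiewicz--Savin \cite{KS}.

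The plan of the proof of Theorem \ref{thm:mod} is that of \cite{KM90}: one needs a closed form which becomes exact when the lowering operator of $\SL_2$ is applied. The new ingredient is the construction of this form, in Proposition \ref{prop:cocycle}. The archimedean minimal representation is the coordinate ring of the complex cone of rank one elements. Away from a small subset, this cone is a spinor bundle of rank $8$ over a quadric cone, and our form is the volume element of the fibre. The exactness statement comes down to the fact that $\mathcal O(-1)$ has no sections on a quadric. For Theorem \ref{thm:span} we integrate over one line and obtain a Rankin--Selberg integral. This use of the $\Spin_9$ period follows Shan \cite{Shan}, who credits the strategy to Gan.

We give three applications.

\begin{corollary}\label{cor:cayley}
On every $X_K$, the Cayley class is a rational linear combination of classes of octonionic lines.
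\end{corollary}

\begin{corollary}\label{cor:tau}
Let $k=\Q$ and $\epsilon=-1$, and let $\Gamma$ be the stabilizer of $J_\Z$ in $G(\Q)$. For $n\ge1$ put $Z_n=\sum\sigma_3(c(T))[Z(T)]$, summed over the $\Gamma$-orbits of $T\in J_1^+\cap J_\Z$ with $(T,E)=n$. Then, with $\tau_\Delta$ denoting Ramanujan's function,
\[Z_n=\tau_\Delta(n)\,Z_1+\frac{273}{691}\bigl(\sigma_{11}(n)-\tau_\Delta(n)\bigr)\,\kappa.\]
\end{corollary}

The group $G$ is split at every finite place, so one may take $K$ to be a product of hyperspecial subgroups.

\begin{corollary}\label{cor:dim}
Suppose that $k\ne\Q$ and that $K$ is hyperspecial at every finite place. Then the closed octonionic lines span a subspace of $H^8(X_K,\Q)$ of dimension $1+h$. Here $h$ is the number of cuspidal representations of $\PGL_2(\A)$ of parallel weight $12$ and level one.
\end{corollary}

\subsection{Notation}
We write $\A$ and $\A_f$ for the adeles and the finite adeles of $k$. The diagonal idempotents of $J$ are $e_1,e_2,e_3$, and $T^\#$ is the adjugate of $T$. Thus $T$ has rank one if $T\ne0$ and $T^\#=0$. Let $M$ be the group of similitudes of the determinant, with similitude character $\mu$. The adjoint of $m\in M$ for the trace pairing is $m^*$. The letter $T$ is reserved for elements of the dual of $J$, identified with $J$ by the trace pairing, and $M$ acts on these by $(m^*)^{-1}$. See \cite{SV} for the standard facts on $J$, $M$ and $G$.

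Let $\OO$ be the real octonion division algebra and $\JJ=H_3(\OO)$. At each real place we identify $J\otimes k_v$ with $\JJ$ after multiplying the third row and column by $|\epsilon|_v^{-1/2}$, and we make the dual change in $T$. Then $E=\diag(1,1,-1)$ at $v_1$, and $E=1$ at the other real places. Put $G_1=G(k_{v_1})$, so that $D=G_1\cdot1$. The stabilizer of $1$ in $G_1$ is $K_1\simeq\Spin(9)$.

We write elements of $\JJ$, or of its complexification, as
\[z=(y,w,a)=\begin{pmatrix}y&w\\ w^*&a\end{pmatrix},\qquad y\in H_2(\OO),\quad w\in W=\OO^2,\quad a\in\R.\]
We have $W=W_1\oplus W_2$, where $W_j$ is the $(j,3)$ entry. The octonion norm makes $W$ a Euclidean space, which we identify with its dual. Finally, for $b\in\JJ$ we let $A_b$ be the element $z\mapsto bz+zb$ of the Lie algebra of $M(\R)$.

\section{Precise statements, and consequences}\label{sec:statements}
In this section we define the cycles and the theta functions, and we recall the local results that we use. We then restate Theorem \ref{thm:mod} and deduce the corollaries from the two main theorems.

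\subsection{The octonionic lines}\label{subsec:lines}
The Cartan decomposition of $G_1$ is $\mathrm{Lie}(G_1)=\mathrm{Lie}(K_1)\oplus\{A_w:w\in W\}$. So $W$ is the tangent space of $D$ at $1$, and we give $D$ the resulting invariant metric. For $x=h\cdot1\in D$ we have $x-E=2he_3$. Hence, for positive semidefinite $T\in\JJ$,
\[\rho(T,x):=\tfrac12(T,x-E)=(h^*T,e_3)\ge0,\]
and $L_T$ is the zero set of $\rho(T,\cdot)$.

Let $U\simeq\Spin_9$ be the stabilizer of $e_1$ in $G$. It makes no difference whether $e_1$ is regarded in $J$ or in the dual, because the $G$-invariant trace form of the Jordan structure with unit $E$ identifies the two. The group $U_1=U(k_{v_1})$ is $\Spin(8,1)$. Its orbit $U_1\cdot1$ is totally geodesic, with tangent space $W_2$ and normal space $W_1$ at $1$. The octonionic lines are the $G_1$-translates of this orbit.

\begin{lemma}\label{lem:rho}
Let $T\in\JJ$ be positive semidefinite of rank one, and put $n=(T,E)$. If $n\le0$ then $\rho(T,x)>0$ for all $x\in D$. If $n>0$ then $T$ is $G_1$-conjugate to $ne_1$, the set $L_T$ is a line, and $\rho(T,x)=n\sinh^2\mathrm{dist}(x,L_T)$.
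\end{lemma}
\begin{proof}
The first claim holds because $(T,x)>0$. Suppose $n>0$. The group $K_1$ moves $T$ to a real matrix supported in rows and columns $1$ and $3$. The elements $\exp(A_w)$ with $w\in W_1$ real act on such matrices through $\SO(1,1)$, and they move $T$ to $ne_1$. By the normal exponential map of $U_1\cdot 1$, every point of $D$ is $u\exp(A_w)\cdot1$ with $u\in U_1$ and $w\in W_1$. After conjugating $w$ by $\Spin(8)$ to be real, one finds $(e_1,\exp(A_w)e_3)=\sinh^2|w|$.
\end{proof}

Since $U_1$ is connected, we can orient all the lines $G_1$-invariantly. Both $W_1$ and $W_2$ are tangent to lines. Let $\vol_j\in\wedge^8W_j$ be their oriented unit volume elements, and orient $D$ by $\vol_1\wedge\vol_2$.

The invariant $8$-forms on $D$ form a one-dimensional space, because $H^8(\OO\mathbf P^2,\R)$ does. We define $\kappa$ to be the class of the invariant form that restricts on every line to $840/\pi^4$ times the volume form. A line in the compact dual $\OO\mathbf P^2$ is an $8$-sphere of radius $1/2$, of volume $\pi^4/840$. So this agrees with the introduction.

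For $T\in J_1^+$ with $(T,E)\gg0$, the cycle $Z(T)=Z(T)_K$ is by definition the $\Gamma$-invariant locally finite cycle $\sum_{T'\in\Gamma T}L_{T'}$ on $D$. This defines a class in $H^8(X,\Q)$ even if $\Gamma$ has torsion. For $n\ne0$, the rank one elements with $(T,E)=n$ form a closed orbit of the algebraic group $G$. By the finiteness theorem of Borel and Harish-Chandra, a lattice therefore meets only finitely many $\Gamma$-orbits of them.

Conversely, suppose that the stabilizer of a line $L$ in $\Gamma$ is a lattice in its stabilizer in $G_1$. By Borel density the two groups have the same fixed space in the dual of $J$, so this space is defined over $k$. It is conjugate to $\R e_1+\R(e_2-e_3)$, and so it contains a unique line of rank one elements. That line is then defined over $k$, and $L=L_T$ for some $T\in J_1^+$.

By strong approximation, $G(k)$ is dense in $G(\A_f)$. Its action on $\cH$ thus extends to a smooth action of $G(\A_f)$, with $\cH^K=H^8(X_K,\C)$. If $K'\subseteq K$, the $K$-average of $[Z(T)_{K'}]$ is a positive multiple of $[Z(T)_K]$. Hence $\cS^K$ is the span of the lines of $X_K$.

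\subsection{Theta functions on $E_7$}\label{subsec:theta}
Let $H$ be the adjoint group of type $E_7$ attached to $J$ by the Koecher--Tits construction. It has a parabolic subgroup $P=MN$ with $N=\{n(Y):Y\in J\}$. At a real place, the identity component $H(\R)^0$ acts on the tube domain $\cT=\{Z\in\JJ_\C:\mathrm{Im}\,Z>0\}$. Let $K_\infty$ be the stabilizer of $i=i1$. The derivative of $g$ at $Z$ lies in $M(\C)$, and we denote its similitude factor by $\mu(g,Z)$. A holomorphic function $f$ on $\cT$ has the weight four lift
\[\widetilde f(g)=\mu(g,i)^2f(g\cdot i),\qquad g\in H(\R)^0.\]
We use the same notation on $\cT^d$ and $H_\infty^0=\prod_jH(k_{v_j})^0$.

The idempotents $e_j$ give a homomorphism to $H$ from the group of triples $(g_1,g_2,g_3)\in\GL_2^3$ with equal determinants. It sends $\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ in the $j$-th factor to $n(be_j)$. It sends the triple with all three entries $\diag(t,1)$ to the scalar $t\in M$. Put
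\[R=\{(g_1,g_2)\in\GL_2^2:\det g_1=\det g_2\},\qquad \iota(g_1,g_2)=(g_1,g_2,\delta g_2\delta^{-1})\in H,\]
where $\delta=\diag(\epsilon,1)$. We abbreviate $\iota(g,g)$ to $\iota(g)$. The group $\iota(\PGL_2)$ contains the $n(bE)$, and it forms a dual pair with $G$. The group $U$ commutes with $\iota(\PGL_2)$ and with the first copy of $\SL_2$, hence with all of $\iota(R)$.

Let $I(s)$ be the representation of $H(\A)$ on the functions with $f(pg)=|\mu(p)|^{(s+9)/2}f(g)$ for $p\in P(\A)$. At a finite place $v$ the group $H$ is split. The spherical vector of $I_v(-5)$ generates an irreducible representation $\Pi_v$, the minimal representation \cite{Sav,Wei}. Put $\Pi_f=\bigotimes'_{v<\infty}\Pi_v$. At a real place, let $\cF$ be the $(\mathrm{Lie}\,H,K_\infty)$-module generated by $\widetilde1$, the lift of the constant function. We write $1$ for this generator, and also for the corresponding vector of $\cF^{\otimes d}$.

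\begin{proposition}\label{prop:min}
There is an equivariant embedding $\theta$ of $\cF^{\otimes d}\otimes\Pi_f$ in the space of automorphic forms on $H(\A)$. For $\Phi\in\Pi_f$, the restriction of $\theta(1\otimes\Phi)$ to $H_\infty^0$ is $\widetilde F_\Phi$, for a holomorphic function
\[F_\Phi(Z)=a_\Phi(0)+\sum_{T\in J_1^+}a_\Phi(T)\,q^T,\qquad q^T=e^{2\pi i\sum_j(T,Z_j)}.\]
The coefficients are supported in a lattice, and $a_\Phi(0)\ne0$ for some $\Phi$.
\end{proposition}

The $F_\Phi$ are the theta functions of the introduction. The proposition is essentially known, by Kim \cite{Kim} for $k=\Q$ and by Hanzer--Savin \cite{HS} in general. We need it for the adjoint group and with this archimedean component, so we include a proof in subsection \ref{subsec:residue}.

Suppose that $m\in M(k)$ preserves the positive cone at each real place. Left invariance of $\theta$ under $m$ gives
\begin{equation}\label{eq:equiv}
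a_{m\Phi}(T)=N_{k/\Q}(\mu(m))^{-2}\,a_\Phi(m^*T).
\end{equation}
In particular $\Phi\mapsto a_\Phi(0)$ is invariant under $G(k)$, and hence under $G(\A_f)$. The precise form of Theorem \ref{thm:mod} is as follows.

\begin{theorem}\label{thm:modAgain}
Let $\Phi\in\Pi_f^K$. Then
\begin{equation}\label{eq:series}
a_\Phi(0)\,\kappa+\sum_{n\gg0}\Bigl(\sum_{T\in\Gamma\backslash J_1^+,\ (T,E)=n}a_\Phi(T)[Z(T)]\Bigr)q^n
\end{equation}
is a holomorphic Hilbert modular form of parallel weight $12$ with values in $H^8(X_K,\C)$, for the congruence subgroup $\{\gamma\in\SL_2(k):\iota(\gamma)\Phi=\Phi\}$.
\end{theorem}

We prove this in section \ref{sec:fourier}, and Theorem \ref{thm:span} in section \ref{sec:span}. For the second proof we need the local correspondence. If $v$ is finite and $\pi_v$ is an irreducible representation of $\PGL_2(k_v)$, the maximal $\pi_v$-isotypic quotient of $\Pi_v$ is $\pi_v\otimes\Theta(\pi_v)$. This defines $\Theta(\pi_v)$.

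\begin{theorem}[Karasiewicz--Savin]\label{thm:KS}
If $\pi_v$ is tempered, then $\Theta(\pi_v)$ is nonzero and irreducible. Non-isomorphic tempered representations have non-isomorphic lifts. If $\pi_v$ is the principal series of a unitary character $\chi$, then $\Theta(\pi_v)$ is unitarily induced from the corresponding character of the maximal parabolic subgroup of $G$ with Levi of type $B_3$.
\end{theorem}

This is \cite[Theorems 1.1 and 1.2]{KS}, together with the irreducibility of that induced representation \cite{CJ}. The representations $\pi$ in Theorem \ref{thm:span} are tempered at every finite place \cite{Bla}.

\subsection{Relations among the lines}
The first two corollaries use only Theorem \ref{thm:modAgain}.

\begin{proof}[Proof of Corollary \ref{cor:cayley}]
Averaging over $K$, we find $\Phi\in\Pi_f^K$ with $a_\Phi(0)\ne0$. Let $\ell$ be a linear form on $H^8(X_K,\C)$ that kills every $[Z(T)]$. Applying $\ell$ to \eqref{eq:series} shows that the constant $a_\Phi(0)\ell(\kappa)$ is a modular form of weight $12$. So $\ell(\kappa)=0$, and $\kappa$ is in the complex span of the lines. The second Pontryagin class of $\OO\mathbf P^2$ is six times a generator \cite{BH}. By proportionality $\kappa=\pm p_2(X)/6$ is rational, so it lies in the rational span.
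\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tau}]
By \cite{Kim}, the spherical vector $\Phi$ can be scaled so that $F_\Phi=F_{Kim}$. It is fixed by $G(\widehat\Z)$ and by $\iota(\SL_2(\Z))$. Thus $\kappa/240+\sum Z_nq^n$ has weight $12$ and level one. It therefore equals
\[\kappa\Bigl(\frac1{240}+\frac{273}{691}\sum_{n\ge1}\sigma_{11}(n)q^n\Bigr)+\kappa'\sum_{n\ge1}\tau_\Delta(n)q^n\]
for some class $\kappa'$. The coefficient of $q$ gives $\kappa'=Z_1-\frac{273}{691}\kappa$.
\end{proof}

\subsection{The span at hyperspecial level}
Corollary \ref{cor:dim} follows by taking $K$-invariants in Theorem \ref{thm:span} and applying the next lemma.

\begin{lemma}
Let $K_v\subseteq G(k_v)$ be hyperspecial and let $\pi_v$ be tempered. Then $\Theta(\pi_v)^{K_v}$ has dimension one if $\pi_v$ is unramified, and it is zero otherwise.
\end{lemma}
\begin{proof}
The unramified case is contained in Theorem \ref{thm:KS}. For the converse, conjugate by $M(k_v)$. We may then assume that $E=1$ and that $K_v$ is the automorphism group of the split Albert algebra $J_\fo$ over the valuation ring $\fo$. Let $\varpi$ be a uniformizer, and let $\psi$ be an additive character of conductor $\fo$.

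We use the following model \cite{Sav,SW}. The space $\Pi_v$ consists of locally constant functions on the set of rank one elements. The element $n(Y)$ acts by multiplication by $\psi((T,Y))$, and $M$ acts by translation, up to a character. The compactly supported functions lie in $\Pi_v$, and $N$ acts trivially on the quotient by them. The spherical vector $\Phi_0$ is supported in $J_\fo$ and is nonzero on the primitive elements.

Let $\Omega$ be the set of rank one elements of trace $1$. In this model, restriction to $\Omega$ identifies the $\psi$-coinvariants of $\Pi_v$ under $\{n(bE)\}$ with $C_c^\infty(\Omega)$. Since $\pi_v$ is generic, the quotient map $\Pi_v\to\pi_v\otimes\Theta(\pi_v)$ induces a surjection
\begin{equation}\label{eq:surj}
C_c^\infty(\Omega)^{K_v}\to\Theta(\pi_v)^{K_v}.
\end{equation}

We claim that $K_v$ is transitive on the primitive rank one elements of $J_\fo$ with a given trace. Over the residue field, $F_4$ has two orbits on rank one lines \cite{CC}. They are represented by $e_1$ and by a highest weight vector, which has trace zero and is scaled arbitrarily by the torus. So the claim holds modulo $\varpi$. At either representative the rank one cone is smooth of dimension $17$, the trace is a submersion, and the Lie algebra of $G$ moves the point in $16$ independent directions. The orbit map to a fibre of the trace is therefore smooth, and the claim follows from Hensel's lemma.

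Thus the $K_v$-orbits on $\Omega$ are the sets $\Omega_m=\{T\in\Omega:\varpi^mT\text{ is primitive}\}$ for $m\ge0$. The function $T\mapsto\Phi_0(\varpi^mT)$ is nonzero on $\Omega_m$ and zero on $\Omega_{m'}$ for $m'>m$. These functions therefore span $C_c^\infty(\Omega)^{K_v}$. Up to scalars, they are translates of $\Phi_0$ by $\PGL_2(k_v)$. If $\Theta(\pi_v)^{K_v}\ne0$, it follows from \eqref{eq:surj} that $\Phi_0$ has nonzero image in $\pi_v\otimes\Theta(\pi_v)$. As $\PGL_2(\fo)$ fixes $\Phi_0$, the representation $\pi_v$ is unramified.
\end{proof}

\section{A cocycle in the minimal representation}\label{sec:cocycle}
This section has three parts. We first describe $\cF$ as a ring of polynomials. We then prove Proposition \ref{prop:min}. Finally we construct the cocycle on which both theorems rest.

\subsection{The Fock model}
We work at one real place. Let $\p^+$ and $\p^-$ be the two abelian summands of the complexified tangent space of $\cT$, with $\p^-$ the one that kills $\widetilde f$ for all holomorphic $f$. For $b\in\JJ$ write $A_b=X_b^++X_b^-$, with $X_b^\pm\in\p^\pm$. We identify the enveloping algebra of $\p^+$ with $\C[\JJ_\C]$ by sending $X_b^+$ to the linear form $z\mapsto(b,z)$.

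In the bounded model of $\cT$, the algebra $\p^+$ acts by translations. So for a polynomial $Q$, acting by right differentiation, we have
\begin{equation}\label{eq:taylor}
(Q\widetilde f)(1)=Q(\partial_\zeta)\Bigl[\det(1-\zeta)^{-4}f\bigl(i(1+\zeta)(1-\zeta)^{-1}\bigr)\Bigr]_{\zeta=0}.
\end{equation}
Put $f_T(Z)=e^{2\pi i(T,Z)}$. Then $(Q\widetilde f_T)(1)=Q^\flat(T)e^{-2\pi\tr T}$, where
\begin{equation}\label{eq:flat}
Q^\flat(T)=Q(\partial_\zeta)\Bigl[\det(1-\zeta)^{-4}e^{-4\pi(T,\,\zeta(1-\zeta)^{-1})}\Bigr]_{\zeta=0}.
\end{equation}
If $Q$ is homogeneous, then $Q^\flat(T)$ is $Q(-4\pi T)$ plus terms of lower degree.

Let $\cC=\{z\in\JJ_\C:z^\#=0\}$. This cone has dimension $17$. It is the closure of a highest weight orbit, and hence it is normal \cite{VP}.

\begin{lemma}\label{lem:fock}
The map $Q\mapsto Q\widetilde1$ identifies $\cF$ with the coordinate ring $\C[\cC]$. The operator $X_b^+$ is multiplication by $(b,z)$, and $X_b^-$ lowers the degree by one.
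\end{lemma}
\begin{proof}
We recall this standard fact from the results of \cite{FK}. Under $K_\infty$, the ring $\C[\JJ_\C]$ is a sum of inequivalent irreducible spaces $\mathcal P_{\mathbf m}$, indexed by $m_1\ge m_2\ge m_3\ge0$. Those with $m_2>0$ make up the ideal of $\cC$. The $\mathbf m$-component of $\det(1-\zeta)^{-4}$ is a nonzero polynomial times the product of rising factorials $(4)_{m_1}(0)_{m_2}(-4)_{m_3}$.

By the Iwasawa decomposition, $\mathcal P_{\mathbf m}$ kills $\widetilde1$ if and only if $(Q\widetilde1)(1)=0$ for all $Q\in\mathcal P_{\mathbf m}$. By \eqref{eq:taylor}, this happens exactly when $m_2>0$. The map is onto because $\p^-$ kills $\widetilde1$ and $K_\infty$ acts on it by a character. The grading is given by the center of $K_\infty$, which proves the last claim.
\end{proof}

\subsection{The residue of the Eisenstein series}\label{subsec:residue}
We now prove Proposition \ref{prop:min}. The method is the usual one of reducing the constant term to rank one and reading off the differential equations from it. Compare \cite[section 4.1]{PolE8} and \cite[section 5]{PolSW}, over $\Q$.

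Let $f_s\in I(s)$ be the flat section that is spherical at the finite places and transforms under $K_\infty$ like $\widetilde1$ at the real places. Let $\mathrm{Eis}(g,s)$ be its Eisenstein series. The relative root system of $H$ has type $C_3$, and the anisotropic kernel has type $D_4$. The roots in $N$ are the $2\varepsilon_i$, of multiplicity $1$, and the $\varepsilon_i+\varepsilon_j$ with $i<j$, of multiplicity $8$. With respect to the minimal parabolic $P_0$, the section $f_s$ has normalized exponent $(\lambda_1,\lambda_2,\lambda_3)=(s-8,s,s+8)$.

The constant term of $\mathrm{Eis}(g,s)$ along $P_0$ is a sum of eight intertwining integrals. They are indexed by the Weyl elements that keep the positive roots of $M$ positive. Each integral is a flat section times a product of rank one factors, one for each root made negative. Up to entire functions without zeros, the factor of $2\varepsilon_i$ is
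\[\frac{\zeta_k(\lambda)}{\zeta_k(\lambda+1)}\left(\frac{\Gamma(\lambda)}{\Gamma(\frac{\lambda+5}2)\Gamma(\frac{\lambda-3}2)}\right)^d,\qquad\lambda=\lambda_i,\]
and the factor of $\varepsilon_i+\varepsilon_j$ is
\[\frac{\zeta_k(\nu)\zeta_k(\nu-3)}{\zeta_k(\nu+1)\zeta_k(\nu+4)}\left(\frac{\Gamma(\nu)}{\Gamma(\nu+4)}\right)^d,\qquad \nu=\frac{\lambda_i+\lambda_j}2.\]
The zeta functions come from the Gindikin--Karpelevich formula. In the second case the eight absolute roots contribute the arguments $\nu\pm3,\nu\pm2,\nu\pm1,\nu,\nu$. The gamma factors are the weight four integral on $\SL_2(\R)$ and the spherical integral on $\Spin(9,1)$.

At $s=5$ the values of $\lambda$ are $-3,5,13$, and those of $\nu$ are $1,5,9$. Since $k$ is totally real, $\zeta_k$ has a zero of order $d$ at $-2$ and is nonzero at $-3$. So the factor with $\nu=1$ vanishes to order $d-1$, and the factor with $\lambda=-3$ has a pole of order $d$. The other four factors are finite and nonzero. The value $\lambda=-3$ belongs to the highest root $2\varepsilon_1$, and only the longest of the eight Weyl elements makes this root negative. The constant term therefore has a simple pole at $s=5$, and its residue is a nonzero multiple of $f_{-5}$.

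The Laurent coefficients of $\mathrm{Eis}(g,s)$ have cuspidal support in $P_0$. So they, and the forms they generate, are determined by their constant terms along $P_0$ \cite{MW}. Hence $\mathrm{Eis}(g,s)$ has a simple pole at $s=5$, and the module generated by its residue is isomorphic to the module generated by $f_{-5}$. That module is $\cF^{\otimes d}\otimes\Pi_f$. This defines $\theta$.

Since $\p^-$ kills $1$, each $F_\Phi$ is holomorphic. It is periodic and of moderate growth, so its Fourier coefficients are supported on the totally positive semidefinite elements of a lattice. Let $Q$ be an entry of $z^\#$, acting at $v_1$. By Lemma \ref{lem:fock} it kills $\widetilde F_\Phi$, and so it kills $\widetilde f_T$ whenever $a_\Phi(T)\ne0$. Evaluating at the scalars $t>0$ of $M(\R)$ gives $Q^\flat(tT)=0$. The leading term in $t$ gives $Q(T)=0$, so $T^\#=0$.

Finally, $H(\A)=M(k)H_\infty^0H(\A_f)$. If every $a_\Phi(0)$ were zero, the residue would have zero constant term along $N$, and hence along $P_0$. This is not the case, and Proposition \ref{prop:min} is proved. \qed

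\subsection{The cocycle}\label{subsec:cocycle}
We now work at $v_1$. The relative Lie algebra cochains of $(G_1,K_1)$ with values in $\cF$ are the elements of $(\wedge^\bullet W\otimes\cF)^{K_1}$. We view them as $K_1$-equivariant regular maps $\xi:\cC\to\wedge^\bullet W_\C$. If $b_1,\dots,b_{16}$ is an orthonormal basis of $W$, the differential is
\[d=d^++d^-,\qquad d^\pm=\sum_ib_i\wedge X^\pm_{b_i}.\]
On $W$ the trace pairing is twice the Euclidean one, so
\begin{equation}\label{eq:dplus}
(d^+\xi)(y,w,a)=2\,w\wedge\xi(y,w,a).
\end{equation}

The Lie algebra $\mathfrak{sl}_2$ acts on the cochains through $\iota$, and it commutes with $d$. Consider first the three copies of $\SL_2(\R)$ attached to the $e_j$. The raising and lowering operators of the $j$-th copy are $X_{e_j}^+$ and $X_{e_j}^-$. Its rotation group acts on $1\in\cF$ with weight $4$, and multiplication by a coordinate of the $(l,m)$ entry of $z$ adds $\delta_{lj}+\delta_{mj}$ to the weight.

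The map $\iota$ conjugates the third copy by $\diag(-1,1)$. This reverses the weight and exchanges raising with lowering. Hence the lowering operator of $\iota(\SL_2)$ is
\begin{equation}\label{eq:lower}
\cL=X^-_{e_1+e_2}+X^+_{e_3},
\end{equation}
where $X_{e_3}^+$ is multiplication by $a$. Say that a function on $\cC$ has \emph{bidegree} $(m,m')$ if the substitution $(y,w,a)\mapsto(s^2y,stw,t^2a)$ multiplies it by $s^mt^{m'}$. Such a function has degree $(m+m')/2$. Under $\iota(\SO(2))$ it has weight $4+m-m'$.

\begin{proposition}\label{prop:cocycle}
There are an $8$-cochain $\varphi$ of bidegree $(8,0)$ and a $7$-cochain $\varphi'$ of bidegree $(7,1)$ with the following properties.
\begin{enumerate}
\item The cochain $\varphi$ has weight $12$, and $d\varphi=0$.
\item One has $\cL\varphi=d\varphi'$.
\item For $j=1,2$ one has $\varphi(e_j)=\vol_j$, and the component of $\varphi(z)$ along $\vol_j$ is $z_{jj}^4$.
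\end{enumerate}
\end{proposition}
\begin{proof}
Put $\widetilde y=\tr(y)-y$. The equation $z^\#=0$ reads
\[\det y=0,\qquad\widetilde yw=0,\qquad ww^*=ay.\]
Let $\cQ=\{y\ne0:\det y=0\}$, the punctured cone over a smooth quadric of dimension $8$. For $y\in\cQ$ put $W(y)=\{w\in W_\C:\widetilde yw=0\}$.

The group $M(\C)$ contains a subgroup $S\simeq\Spin_{10}(\C)$, containing $K_1$, which fixes $a$ and acts on $y$ and $w$ by the vector and half-spin representations. The map $w\mapsto ww^*$ is $S$-equivariant, and $S$ is transitive on $\cQ$. For $y=e_1$ we have $W(y)=W_{1,\C}$, and on this space $ww^*$ is the octonion norm of $w$ times $e_1$. It follows that the $W(y)$ form an $S$-equivariant vector bundle of rank $8$ on $\cQ$, whose total space is $\cC^\circ=\{z\in\cC:y\ne0\}$.

On the complement of $\cC^\circ$ in $\cC$, we have $y=0$ and both entries of $w$ have norm zero. So the complement has dimension at most $15$. As $\cC$ is normal of dimension $17$, every regular function on $\cC^\circ$ extends to $\cC$.

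\textbf{The cochain $\varphi$.} The stabilizer of $e_1$ in $S$ is $\Spin_8(\C)\ltimes\C^8$. It has no nontrivial characters, so it fixes $\vol_1$. There is thus a unique $S$-equivariant regular map $\varphi:\cQ\to\wedge^8W_\C$ with $\varphi(e_1)=\vol_1$. For every $y$, the element $\varphi(y)$ is a generator of $\wedge^8W(y)$.

The cocharacter
\begin{equation}\label{eq:cochar}
z\mapsto\diag(t,t^{-1},1)\,z\,\diag(t,t^{-1},1)
\end{equation}
of $S$ multiplies $e_1$ by $t^2$ and $\vol_1$ by $t^8$. So $\varphi$ is homogeneous of degree $4$. We regard it as a function on $\cC^\circ$ and extend it to $\cC$. It is a cochain of bidegree $(8,0)$, and therefore of weight $12$.

On $\cC^\circ$ we have $w\in W(y)$, so $d^+\varphi=0$ by \eqref{eq:dplus}. The cochain $d^-\varphi$ has degree $3$ and weight $12$. In degree $3$ all weights are at most $10$, so $d^-\varphi=0$. This proves (1).

The component of $\varphi$ along $\vol_1$ is a quartic that is multiplied by $t^8$ under \eqref{eq:cochar}. The only quartic monomial with this property is $z_{11}^4$, and the value at $e_1$ fixes the constant. This proves (3) for $j=1$. An element of $K_1$ that exchanges $e_1$ and $e_2$ takes $\vol_1$ to $\vol_2$, which gives the case $j=2$.

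\textbf{The cochain $\varphi'$.} For $z=(y,w,a)\in\cC^\circ$, define a linear form $\ell_z$ on $W(y)$ by
\[ww'^*+w'w^*=2\,\ell_z(w')\,y,\qquad w'\in W(y).\]
This makes sense for $y=e_1$, and hence for all $y$ by equivariance. Note that $\ell_z(w)=a$. Let $\varphi'(z)\in\wedge^7W(y)$ be one half of the contraction of $\varphi(y)$ with $\ell_z$. This map is regular on $\cC^\circ$ and $S$-equivariant, and it has bidegree $(7,1)$. It extends to a cochain. Contracting the identity $w\wedge\varphi(y)=0$ with $\ell_z$ gives
\[d^+\varphi'=2\,w\wedge\varphi'=a\,\varphi.\]

\textbf{The remainder.} By \eqref{eq:lower} and the last identity,
\[\beta:=\cL\varphi-d\varphi'=X^-_{e_1+e_2}\varphi-d^-\varphi'.\]
This cochain has degree $3$ and weight $10$. So it has bidegree $(6,0)$, which means that it is a cubic polynomial in $y$ alone. It is closed, because $d\beta=\cL\,d\varphi-d^2\varphi'=0$. The part of $d\beta$ of degree $4$ is $d^+\beta$. Thus $w\wedge\beta(y)=0$ for all $y\in\cQ$ and all $w\in W(y)$.

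An $8$-vector that is killed by wedging with every vector of an $8$-dimensional subspace lies in the top exterior power of that subspace. Hence $\beta(y)=f(y)\varphi(y)$, where $f$ is regular on $\cQ$ and homogeneous of degree $-1$. Such an $f$ is a global section of $\mathcal O(-1)$ on the projective quadric, so $f=0$. This proves (2).
\end{proof}

\section{Fourier expansion of the theta form}\label{sec:fourier}
In this section we prove Theorem \ref{thm:modAgain}. We turn $\varphi$ into a modular form with values in $H^8(X,\C)$, and then we identify its Fourier coefficients.

\subsection{The theta form}
For $Q\in\cF$, we also write $Q$ for $Q\otimes1\otimes\dots\otimes1\in\cF^{\otimes d}$. Let $\Phi\in\Pi_f^K$, let $g\in\PGL_2(\A)$, and let $\xi=\sum\eta_j\otimes Q_j$ be a cochain. Define a differential form on $D$ by
\[\vartheta(g;\xi,\Phi)_{h\cdot1}=\sum_j\theta(Q_j\otimes\Phi)(\iota(g)h)\,\eta_j,\qquad h\in G_1,\]
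where $h$ is used to identify $W$ with the cotangent space at $h\cdot1$. The compact groups $G(k_{v_j})$, $j\ge2$, fix $1\in\cF$, and $K$ fixes $\Phi$. So this form is $\Gamma$-invariant. The map $\xi\mapsto\vartheta(g;\xi,\Phi)$ commutes with $d$ \cite[Chapter VII]{BW}. We may thus put
\[\vartheta(\Phi)(g)=\pi^{-4}\,[\vartheta(g;\varphi,\Phi)]\in H^8(X_K,\C).\]

Let $\cA$ be the space of holomorphic automorphic forms on $\PGL_2(\A)$ of parallel weight $12$. These are the forms that have weight $12$, and are killed by the lowering operator, at each real place.

\begin{proposition}\label{prop:hol}
One has $\vartheta(\Phi)\in\cA\otimes H^8(X_K,\C)$. The resulting map $\vartheta:\Pi_f\to\cA\otimes\cH$ is equivariant for $\PGL_2(\A_f)\times G(\A_f)$.
\end{proposition}
\begin{proof}
The space $H^8(X_K,\C)$ is finite-dimensional, and its linear forms are given by integration against closed $8$-forms of compact support. Each such integral of $\vartheta(g;\varphi,\Phi)$ is a smooth function of moderate growth on $\PGL_2(k)\backslash\PGL_2(\A)$. At $v_1$ it has weight $12$ and is killed by the lowering operator, by Proposition \ref{prop:cocycle} and Stokes' theorem. At the other real places $\iota$ is the diagonal embedding in $\SL_2^3$. There the vector $1$ has weight $4+4+4$ and is killed by the lowering operator. Equivariance under $\PGL_2(\A_f)\times G(k)$ is clear, and $G(k)$ is dense in $G(\A_f)$.
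\end{proof}

Lift $\varphi$ to a $K_1$-equivariant homogeneous quartic map $\JJ_\C\to\wedge^8W_\C$, and apply \eqref{eq:flat} to its components. For $T\in\JJ$ define an $8$-form $\omega(T)$ on $D$ by
\[\omega(T)_x=\pi^{-4}\,\varphi^\flat(h^*T)\,e^{-4\pi\rho(T,x)},\qquad x=h\cdot1.\]
Let $\tau$ be a point in the product of $d$ upper half planes, with imaginary part $t=(t_1,\dots,t_d)$. Put $g_\tau=\left(\begin{smallmatrix}t&\mathrm{Re}\,\tau\\0&1\end{smallmatrix}\right)$. Then $\iota(g_\tau)$ acts on $\cT^d$ by $Z\mapsto tZ+\mathrm{Re}(\tau)E$, and $\mu(t)=t^3$. We differentiate the Fourier series of $F_\Phi$ term by term, and use that $\tr(h^*T)=(T,E)+2\rho(T,x)$ at $v_1$. This gives
\begin{equation}\label{eq:expansion}
(t_1\cdots t_d)^{-6}\,\pi^{-4}\,\vartheta(g_\tau;\varphi,\Phi)=\sum_{T\in J_1^+\cup\{0\}}a_\Phi(T)\,\omega(t_1T)\,q^{(T,E)}.
\end{equation}

\subsection{The individual terms}
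\begin{lemma}\label{lem:const}
The form $\omega(0)$ represents $\kappa$.
\end{lemma}
\begin{proof}
It is $G_1$-invariant. The ideal of $\cC$ kills $\widetilde1$, so $Q^\flat(0)$ depends only on the restriction of $Q$ to $\cC$. By Proposition \ref{prop:cocycle}(3), the component of $\varphi^\flat(0)$ along $\vol_1$ is therefore
\[(z_{11}^4)^\flat(0)=\frac{d^4}{ds^4}(1-s)^{-4}\Big|_{s=0}=4\cdot5\cdot6\cdot7=840.\qedhere\]
\end{proof}

\begin{lemma}\label{lem:thom}
Let $T\in\JJ$ be positive semidefinite of rank one, and let $\eta$ be a compactly supported $8$-form on $D$. As $t\to\infty$, the integral $\int_D\omega(tT)\wedge\eta$ tends to $\int_{L_T}\eta$ if $(T,E)>0$, and to $0$ otherwise.
\end{lemma}
\begin{proof}
By the remark after \eqref{eq:flat}, we have, uniformly on the support of $\eta$,
\[\omega(tT)_x=\bigl((4t)^4\varphi(h^*T)+O(t^3)\bigr)e^{-4\pi t\rho(T,x)}.\]
If $(T,E)\le0$, then $\rho$ has a positive lower bound there, and the limit is zero.

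Otherwise we may assume that $T=ne_1$ with $n>0$, by Lemma \ref{lem:rho}. Use the normal coordinates $h=u\exp(A_w)$, with $u\in U_1$ and $w\in W_1$. Then $\rho=n\sinh^2|w|$ and $\varphi(h^*T)=n^4\vol_1+O(|w|)$. At $w=0$, the form $\vol_1$ is the oriented volume form of the normal space of $L_T$. Substitute $w=w'/\sqrt t$, which multiplies the measure by $t^{-4}$. Since $\sinh|w|\ge|w|$, dominated convergence applies. The error terms disappear, and the limit is
\[\int_{\R^8}(4n)^4e^{-4\pi n|w'|^2}\,dw'\cdot\int_{L_T}\eta=\int_{L_T}\eta.\qedhere\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:modAgain}}
We show that \eqref{eq:series} is the Fourier expansion of $\vartheta(\Phi)$. The theorem then follows from Proposition \ref{prop:hol}.

Take a closed compactly supported $8$-form on $X$. By a partition of unity it is $\sum_{\gamma\in\Gamma}\gamma^*\eta$, for a compactly supported form $\eta$ on $D$. Its pairing with \eqref{eq:expansion} is $\sum_{n\in k}c_n(t_1)q^n$, where
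\[c_n(t)=\sum_{(T,E)=n}a_\Phi(T)\int_D\omega(tT)\wedge\eta.\]
The pairing is holomorphic in $\tau$, so each $c_n(t)$ is independent of $t$. We compute it by letting $t\to\infty$.

The limit may be taken term by term. Indeed, fix $n$ and let $B$ be the support of $\eta$. The $T$ that occur lie in a lattice, and they are bounded at $v_2,\dots,v_d$. At $v_1$ they satisfy $(T,x)=n+2\rho(T,x)$. So only finitely many of them have $\rho(T,x)\le1$ for some $x\in B$. For the others, and for $t\ge1$ and $x\in B$,
\[|\omega(tT)_x|\ll(t\rho(T,x))^4e^{-4\pi t\rho(T,x)}\ll e^{-2\pi\rho(T,x)}.\]
The sum $\sum_{(T,E)=n}|a_\Phi(T)|e^{-2\pi\rho(T,x)}$ converges uniformly on $B$. This follows from the absolute convergence of the Fourier series of $F_\Phi$ at the points $(ix/2,i,\dots,i)$.

Now apply Lemmas \ref{lem:const} and \ref{lem:thom}. The term $T=0$ contributes $a_\Phi(0)\kappa$. For $T\in J_1^+$, the number $(T,E)$ is positive at $v_2,\dots,v_d$. So $T$ contributes $a_\Phi(T)\int_{L_T}\eta$ if $(T,E)$ is totally positive, and it contributes nothing otherwise. Grouping the $T$ into $\Gamma$-orbits gives \eqref{eq:series}. \qed

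\section{The span of the lines}\label{sec:span}
In this section $k\ne\Q$, and we prove Theorem \ref{thm:span}. The first step is to check that the generating series detect each line separately. The second is to show that every cuspidal $\pi$ occurs in them.

\subsection{Separating the lines}
\begin{lemma}\label{lem:sep}
As $\Phi$ varies in $\Pi_f$, the coefficients of \eqref{eq:series} span $\cS$.
\end{lemma}
\begin{proof}
They lie in $\cS$, by Corollary \ref{cor:cayley}, and their span is stable under $G(\A_f)$. Fix $T_0\in J_1^+$ with $n=(T_0,E)\gg0$. By averaging, it suffices to show that $[Z(T_0)_K]$ is in the span for all sufficiently small $K$.

A nonzero modular form of weight four is not constant, so some $a_\Phi(T)$ with $T\ne0$ is nonzero. The group $M(k)$ is transitive on rank one elements. An element that carries one member of $J_1^+$ to another preserves the positive cone at each real place. So by \eqref{eq:equiv} we may choose $\Phi$ with $a_\Phi(T_0)\ne0$. Let $K$ be any compact open subgroup that fixes $\Phi$.

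We claim that if $T,T'\in J_1^+$ have $(T,E)=(T',E)=n$, and $T'=g_fT$ with $g_f\in K$, then $T'\in\Gamma T$. The stabilizer $G_T$ is a form of $\Spin_9$ that is noncompact at $v_1$. The elements of $G$ that take $T$ to $T'$ form a $G_T$-torsor. It has points at $v_1$ by Lemma \ref{lem:rho}. It has points at the other real places because compact $F_4$ is transitive on primitive idempotents. By the Hasse principle for simply connected groups \cite{PR}, it has a point $g\in G(k)$. By strong approximation for $G_T$, we can write $g^{-1}g_f=g'g_f'$ with $g'\in G_T(k)$ and $g'_f\in K$. Then $gg'\in\Gamma$ takes $T$ to $T'$, as claimed.

The $T$ with $(T,E)=n$ and $a_\Phi(T)\ne0$ fall into finitely many $\Gamma$-orbits. By the claim, their $K$-orbits are disjoint compact subsets of $J\otimes\A_f$. Choose a $K$-invariant Schwartz--Bruhat function $\alpha$ that is $1$ on $KT_0$ and $0$ on the other orbits. Integrating the translates $n(Y)\Phi$ against the Fourier transform of $\alpha$ gives a vector $\Phi'\in\Pi_f^K$ with $a_{\Phi'}(T)=\alpha(T)a_\Phi(T)$. The $n$-th coefficient of the series of $\Phi'$ is $a_\Phi(T_0)[Z(T_0)_K]$.
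\end{proof}

\subsection{The period over a line}
Since $k\ne\Q$, the group $U$ is anisotropic. For $r\in R(\A)$ put
\[I_\Phi(r)=\int_{U(k)\backslash U(\A)}\theta(z_{22}^4\otimes\Phi)(\iota(r)u)\,du.\]
The line $L_{e_1}$ has tangent space $W_2$, and the component of $\varphi$ along $\vol_2$ is $z_{22}^4$. For $\Phi\in\Pi_f^K$, strong approximation for $U$ therefore gives
\begin{equation}\label{eq:period}
I_\Phi(g,g)=c_K\int_{Z(e_1)}\vartheta(\Phi)(g),\qquad c_K>0.
\end{equation}

Let $\cB$ be the space of holomorphic automorphic forms on $R(\A)$ that are invariant under the scalars and have weight $(4,8)$ at every real place. The constant term of such a form means its constant term along the product of the two upper unipotent groups.

\begin{lemma}\label{lem:period}
One has $I_\Phi\in\cB$. If $a_\Phi(0)\ne0$, then the constant term of $I_\Phi$ is nonzero.
\end{lemma}
\begin{proof}
At $v_2,\dots,v_d$ the vector $1$ is holomorphic of weight $(4,4+4)$. At $v_1$, the vector $z_{22}^4$ has weights $(4,12,4)$ for the three copies of $\SL_2$. So it has weight $(4,12-4)$ for $\iota(R)$. It is killed by $X_{e_1}^-$, which commutes with $X_{e_2}^+$.

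The sum of the two lowering operators of $R$ at $v_1$ is $\cL$. Take the component along $\vol_2$ of the identity $\cL\varphi=d\varphi'$. It shows that $\cL z_{22}^4$ lies in $\sum_{w\in W_2}A_w\cF$. These $A_w$ belong to $\mathrm{Lie}(U_1)$, so the integral over $U$ kills $\cL z_{22}^4$. Hence $I_\Phi\in\cB$.

Only the $T$ with $(T,e_1)=(T,E)=0$ contribute to the constant term at $r=1$. For $T\in J_1^+$ the number $(T,E)$ is positive at $v_2$, so only $T=0$ contributes. The function $z_{22}^4\widetilde1$ is left invariant under $U_1$, and $a_\Phi(0)$ is invariant under $U(\A_f)$. As in Lemma \ref{lem:const}, the constant term at $r=1$ is thus $840\,a_\Phi(0)$ times the volume of $U(k)\backslash U(\A)$.
\end{proof}

The next lemma takes the place of the Siegel--Weil formula that is used in \cite{Shan}.

\begin{lemma}\label{lem:eis}
There are irreducible $\GL_2(\A_f)$-modules $\mathcal E_4$ and $\mathcal E_8$ of holomorphic Eisenstein series, of parallel weights $4$ and $8$ and with unitary central characters, that have the following property. For all $E_4\in\mathcal E_4$ and $E_8\in\mathcal E_8$, the function $E_4(g_1)E_8(g_2)$ on $R(\A)$ equals $I_\Phi$ for some $\Phi\in\Pi_f$.
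\end{lemma}
\begin{proof}
Since $\iota(R)$ commutes with $U$, the space $\mathcal V=\{I_\Phi:\Phi\in\Pi_f\}$ is an $R(\A_f)$-submodule of $\cB$. Both weights exceed $2$. So the Eisenstein series formed from the constant term of an element of $\cB$ converges absolutely, is holomorphic, and has that same constant term. Thus $\cB=\cB^0\oplus\cB^{Eis}$, where $\cB^0$ is the kernel of the constant term map.

The module $\cB^{Eis}$ is a direct sum of representations induced from Hecke characters $\chi$ of the diagonal torus of $R$. On the two copies of $\SL_2$, their normalized exponents have real parts $3$ and $7$. They are therefore irreducible and pairwise non-isomorphic.

Choose $\Phi$ with $a_\Phi(0)\ne0$. We show that the Eisenstein component of $I_\Phi$, which is nonzero, lies in $\mathcal V$. Take a finite place $v$ at which $I_\Phi$ is unramified, with uniformizer $\varpi$ and residue field of order $q_v$. Let $\mathbf t_1$ and $\mathbf t_2$ be the Hecke operators of $\diag(\varpi,\varpi^{-1})$ in the two copies of $\SL_2(k_v)$. Each has degree $q_v^2+q_v$.

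On Eisenstein series of weight $l\in\{4,8\}$, the eigenvalues are $\alpha q_v^l+q_v-1+\alpha^{-1}q_v^{2-l}$ with $|\alpha|=1$. Their absolute values exceed the degree. On a form that is cuspidal in the $j$-th variable, an eigenvalue of $\mathbf t_j$ is at most the degree in absolute value, because cusp forms are bounded. Suppose that a joint eigenvector in $\cB^0$ had both eigenvalues larger than the degree. Its constant term in the second variable is cuspidal in the first, and so vanishes. The eigenvector is then cuspidal in the second variable, and so it vanishes too. The forms of a fixed level make up a finite-dimensional space. Hence a polynomial in $\mathbf t_1$ and $\mathbf t_2$ projects $I_\Phi$ to its Eisenstein component.

It follows that $\mathcal V$ contains the whole summand of $\cB^{Eis}$ that belongs to some $\chi$. The diagonal torus of $R$ is a direct factor of that of $\GL_2\times\GL_2$. So $\chi$ extends to the larger torus, and we can choose the extension to have unitary central characters. The groups $R$ and $\GL_2\times\GL_2$ have the same flag variety. Products of Eisenstein series for the extended character therefore restrict to Eisenstein series for $\chi$.
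\end{proof}

\begin{proposition}\label{prop:nonvan}
Let $\pi$ be a cuspidal representation of $\PGL_2(\A)$ of parallel weight $12$. There are $\Phi\in\Pi_f$ and $f\in\pi\cap\cA$ such that $\int_{Z(e_1)}\vartheta(\Phi)$ has nonzero Petersson product with $f$.
\end{proposition}
\begin{proof}
By \eqref{eq:period} and Lemma \ref{lem:eis}, it suffices to find $E_4\in\mathcal E_4$, $E_8\in\mathcal E_8$ and $f$ with
\[\int_{\PGL_2(k)\backslash\PGL_2(\A)}E_4(g)E_8(g)\overline{f(g)}\,dg\ne0.\]
This is a Rankin--Selberg integral \cite{Jac}. Unfolding $E_8$ turns it into an absolutely convergent integral of the section that defines $E_8$ against the Whittaker functions of $E_4$ and $\overline f$. For factorizable data it is an Euler product.

At a real place, the Whittaker functions on the torus are powers times exponentials, supported on one half line. The local integral is a gamma integral, so it is nonzero. At the finite places in a large finite set $\Sigma$, the Kirillov models contain all compactly supported locally constant functions, and the section may have arbitrarily small support modulo the Borel subgroup. So those local integrals can be made nonzero. With spherical data outside $\Sigma$, the remaining product is
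\[\frac{L^\Sigma(\tfrac52,\pi\otimes\chi_1)\,L^\Sigma(\tfrac{11}2,\pi\otimes\chi_2)}{L^\Sigma(8,\chi_3)},\]
for unitary Hecke characters $\chi_1,\chi_2,\chi_3$. All three Euler products converge absolutely, so this is nonzero.
\end{proof}

\subsection{Proof of Theorem \ref{thm:span}}
By multiplicity one, $\cA=\cA^{Eis}\oplus\bigoplus_\pi\pi_f$. Let $\cS_\pi$ be the smallest subspace of $\cH$ such that the $\pi_f$-component of $\vartheta$ takes values in $\pi_f\otimes\cS_\pi$. Define $\cS_{Eis}$ in the same way. An element of $\cA$ is determined by the Fourier expansions of its $\PGL_2(\A_f)$-translates. So Proposition \ref{prop:hol} and Lemma \ref{lem:sep} give $\cS=\cS_{Eis}+\sum_\pi\cS_\pi$.

The constant terms of $\vartheta(\Phi)$ at all cusps are multiples of $\kappa$, and an Eisenstein series is determined by its constant terms. Hence $\cS_{Eis}\subseteq\C\kappa$. The class $\kappa$ lies in $\cS$. It is nonzero, because it is represented by a nonzero harmonic form on a compact quotient. Thus
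\[\cS=\C\kappa+\sum_\pi\cS_\pi.\]

The $\pi_f$-component of $\vartheta$ factors through the maximal $\pi_f$-isotypic quotient of $\Pi_f$. That quotient is the restricted tensor product of the local quotients $\pi_v\otimes\Theta(\pi_v)$, taken with respect to the images of the spherical vectors. By Proposition \ref{prop:nonvan} the component is nonzero. So almost all of these images are nonzero, the quotient is $\pi_f\otimes\Theta(\pi_f)$, and $\cS_\pi$ is a nonzero quotient of $\Theta(\pi_f)$.

By Theorem \ref{thm:KS}, the representations $\Theta(\pi_f)$ are irreducible, infinite-dimensional and pairwise non-isomorphic. Therefore $\cS_\pi\simeq\Theta(\pi_f)$, and the sum is direct. \qed

\end{document}
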